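\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{On transformations of the classical soliton equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all B\"acklund transformations of the Korteweg--de Vries, sine-Gordon and nonlinear Schr\"odinger equations. Every analytic B\"acklund transformation of one of these equations into itself, of any order and with any finite number of auxiliary variables, is a composition of classical transformations and a point symmetry. We also prove that generic solutions of any one of these equations are independent over every differential field, unless two of them are related by classical transformations.
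\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1883 B\"acklund \cite{Ba} showed how to pass from one surface of constant negative curvature to a family of others by integrating ordinary differential equations. His construction is a transformation of the sine-Gordon equation. Ninety years later, Wahlquist--Estabrook \cite{WE} and Lamb \cite{La} found its counterparts for the Korteweg--de Vries and nonlinear Schr\"odinger equations, and such transformations became a basic tool of soliton theory. We take the three equations in their complex forms
\begin{gather}
q_t=q_{xxx}+6qq_x,\tag{KdV}\\
u_{xt}=\sinh u,\tag{SG}\\
q_t=q_{xx}-2q^2r,\qquad r_t=-r_{xx}+2qr^2.\tag{NLS}
\end{gather}
For instance, if $q$ solves KdV and $\lambda_1$ is a constant, then the system
\[
y_x=\lambda_1-q-y^2,\qquad y_t=\big((4\lambda_1+2q)y-q_x\big)_x
\]
is compatible, and $q+2y_x$ is again a solution. Like all the classical transformations, which we list in Section 2, this one comes from a gauge transformation of the Lax pair.

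Are there any others? This is an instance of what Goursat \cite{Go} called the B\"acklund problem. The difficulty is that a transformation may involve arbitrarily many derivatives and auxiliary variables, may move the independent variables, and has no evident reason to respect the Lax pair.

Earlier work deals with this difficulty in one of three ways. The first is to bound the order and the number of auxiliary variables, as in McLaughlin--Scott \cite{MS}, Clelland \cite{Cl} and Hu \cite{Hu}. The second is to start from a rational gauge transformation and factor it into elementary ones, as in Terng--Uhlenbeck \cite{TU}. The third uses the theory of coverings \cite{KV}. In this way Igonin \cite{Ig} described the finite-dimensional coverings of KdV of arbitrary order and obtained a necessary condition for two equations to be related by a B\"acklund transformation. This does not say which new solutions can be built from a covering. To our knowledge, the transformations of arbitrary order had not been determined for any of the three equations.

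For an ordinary differential equation, the second Painlev\'e equation, the corresponding problem was recently solved by Eagles and Nagloo \cite{EN}. Their idea is to test an unknown transformation on the formal Puiseux solutions at $t=\infty$. There are only finitely many of these, so the transformation must permute them. A generic one determines the transformation. Since logarithmic derivatives of Puiseux series are small, comparing leading terms then constrains the parameters.

A partial differential equation has too many formal solutions for this to apply directly. We apply the idea instead to the linearized equation, with the spectral parameter $\lambda$ in the role of $t$. The Riccati form of the Lax pair has exactly two Puiseux solutions at $\lambda=\infty$, and both are generic. Each gives a formal solution of the linearized equation. We show that the conservation laws make this formal solution rigid, so that every transformation must respect it. Genericity then forces the transformation to act on the Riccati equation by a M\"obius map, and a comparison of leading terms identifies its action on $x$, $t$ and $\lambda$. The result is the following; see Definition \ref{def:BT} for the terminology.

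\begin{thmA}
Every B\"acklund transformation of KdV, SG or NLS into itself is a finite composition of classical transformations, followed by a point symmetry.
\end{thmA}

The factorization takes place over $\mathbb C$, so a real transformation may have complex factors. The same argument describes the algebraic relations among any number of solutions.

\begin{thmB}
Let $L$ be a differential field and let $u_1,\dots,u_n$ be solutions of one of the three equations, each generic over $L$. If their jet coordinates, taken together, are algebraically dependent over $L$, then for some $i\ne j$ the solution $u_i$ is obtained from $u_j$ by finitely many classical transformations.
\end{thmB}

Besides \cite{EN}, we borrow two established tools: the squared eigenfunctions of \cite{GGKM,AKNS}, and the use of pseudodifferential operators to study a linearized equation, which comes from the symmetry approach to integrability \cite{MSS}. The final factorization is classical in nature, and we prove it for completeness.

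Section 2 collects definitions and classical formulas. Section 3 treats the Puiseux solutions, and Section 4 proves the rigidity statement. In Section 5 we put transformations in normal form and deduce both theorems.

\subsection*{AI disclosure} This paper, including its proofs, was written by Claude (Anthropic).

\section{Preliminaries}

Differential fields have characteristic zero and two commuting derivations $\partial_x,\partial_t$. Throughout, $K$ is an algebraically closed differential field, $C$ is its field of constants, and $\cD=K[\partial_x,\partial_t]$. We write $df=f_x\,dx+f_t\,dt$. We often use that a differential field is linearly disjoint, over its own constants, from the constants of any extension.

The letter $u$ stands for the unknown of any of the three equations. For SG, it is $e^u$ that is required to lie in the field. The \emph{jet coordinates} of $u$ are the $\partial_x^iq$ for KdV, the $\partial_x^iq$ and $\partial_x^ir$ for NLS, and $e^u$ together with the $\partial_x^iu,\partial_t^iu$ ($i\geq1$) for SG. A solution is \emph{generic over $L$} if these are algebraically independent over $L$, and \emph{generic} if it is generic over $\mathbb Q$. In the latter case the differential field it generates has constants $\mathbb Q$, so the jet coordinates remain independent over every field of constants.

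\begin{defn}\label{def:BT}
Fix one of the three equations. Let $z=(z_1,\dots,z_m)$, $m\ge0$, be auxiliary variables, and consider germs of analytic functions of $x,t,z$ and finitely many jet coordinates. A \emph{B\"acklund transformation} consists of such germs $X,T,\tilde x,\tilde t,\tilde u$ with the following properties.
\begin{enumerate}
\item The system $z_x=X$, $z_t=T$ is compatible by virtue of the equation. It thus defines commuting total derivatives $\partial_x,\partial_t$.
\item $d\tilde x\wedge d\tilde t\ne0$, and $\tilde u$ solves the equation in the variables $\tilde x,\tilde t$.
\item $\tilde x$, $\tilde t$ and the jet coordinates of $\tilde u$ are functionally independent.
\end{enumerate}
\end{defn}

Condition (3) says that the new solutions satisfy no additional equation. It holds in the usual symmetric definition by a pair of finite-dimensional coverings \cite{KV}.

Each equation has a Lax form $A=U\,dx+V\,dt$ depending on a constant $\lambda$. For KdV and SG,
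\[
U=\begin{pmatrix}0&1\\ \lambda-q&0\end{pmatrix},\qquad
V=\begin{pmatrix}-b_x/2&b\\ (\lambda-q)b-b_{xx}/2&b_x/2\end{pmatrix},
\]
where $b=4\lambda+2q$ for KdV, while $q=-u_{xx}/2-u_x^2/4$ and $b=e^u/(4\lambda)$ for SG. For NLS,
\[
U=\begin{pmatrix}\lambda&q\\ r&-\lambda\end{pmatrix},\qquad
V=\begin{pmatrix}2\lambda^2-qr&2\lambda q+q_x\\ 2\lambda r-r_x&qr-2\lambda^2\end{pmatrix}.
\]
For $\Phi=(\psi,y\psi)^T$, the system $d\Phi=A\Phi$ becomes the \emph{Riccati system}
\begin{equation}\label{ric}
dy=A_{21}-2A_{11}y-A_{12}y^2
\end{equation}
together with $d\psi=\eta(y)\psi$, where $\eta(y)=A_{11}+A_{12}y$. We call the $dx$-component of \eqref{ric} the \emph{$x$-equation}, and write $\eta^x$ for the $dx$-component of $\eta$.

The next three facts are classical \cite{GGKM,AKNS,MaS,LSY} and can be checked by substitution.

\begin{fact}\label{fact:lax}
If $u$ is a solution, then $d\Phi=A\Phi$ is compatible. For any solution $\Phi$, the linearization of the equation at $u$ is solved by
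\[
y\psi^2\ \ \text{(KdV)},\qquad (y-u_x/2)\psi^2\ \ \text{(SG)},\qquad (\psi^2,y^2\psi^2)\ \ \text{(NLS)}.
\]
\end{fact}

\begin{fact}\label{fact:classical}
Each formula below takes a solution $u$ to a solution $\tilde u$, and the accompanying matrix $G$ satisfies $dG=\tilde AG-GA$. Here $y_1$ solves \eqref{ric} at $\lambda=\lambda_1$.
\begin{enumerate}
\item For KdV, $\tilde q=q+2\partial_xy_1$. For SG with $\lambda_1\neq0$, $e^{\tilde u}=e^u(y_1-u_x/2)^2/\lambda_1$. In both cases
\[
G=\begin{pmatrix}-y_1&1\\ \lambda-\lambda_1+y_1^2&-y_1\end{pmatrix}.
\]
For SG, the same matrix with $\lambda_1=0$ and $y_1=u_x/2$ gives $\tilde u=-u$.
\item For NLS, $\tilde q=q_x/2-\lambda_1q-q^2y_1/2$ and $\tilde r=-2y_1$, with
\[
G=\begin{pmatrix}\lambda-\lambda_1-qy_1/2&q/2\\ -y_1&1\end{pmatrix}.
\]
\item For NLS with $q\ne0$, the Toda shift $\tilde q=q((\log q)_{xx}-qr)$, $\tilde r=-1/q$, with
\[
G=\begin{pmatrix}2\lambda-q_x/q&q\\ -1/q&0\end{pmatrix}.
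\]
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:point}
For constants $\alpha\neq0$ and $c$, the following substitutions preserve the equations:
\[
\begin{array}{lllll}
\text{KdV:}&\tilde x=\alpha(x+6ct),&\tilde t=\alpha^3t,&q=\alpha^2\tilde q+c,&\lambda=\alpha^2\tilde\lambda+c;\\
\text{SG:}&\tilde x=\alpha x,&\tilde t=\pm t/\alpha,&e^u=\pm e^{\tilde u},&\lambda=\alpha^2\tilde\lambda;\\
\text{NLS:}&\tilde x=\alpha(x+4ct),&\tilde t=\alpha^2t,&(q,r)=\alpha(E\tilde q,\tilde r/E),&\lambda=\alpha\tilde\lambda+c.
\end{array}
\]
Here $E=e^{2cx+4c^2t}$. After a rescaling of $y$, they also preserve the Riccati systems. The involutions
\begin{align*}
\text{SG:}\quad&(x,t,u,\lambda,y)\mapsto\Big(t,\,x,\,-u,\,\frac1{16\lambda},\,\frac{e^u(y-u_x/2)}{4\lambda}-\frac{u_t}2\Big),\\
\text{NLS:}\quad&(x,t,q,r,\lambda,y)\mapsto(x,-t,r,q,-\lambda,1/y)
\end{align*}
preserve the equations, the Riccati systems and, up to a constant factor, the solutions in Fact \ref{fact:lax}.
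\end{fact}

The \emph{point symmetries} are generated by Fact \ref{fact:point} and the translations. The \emph{classical transformations} are those of Fact \ref{fact:classical}, the conjugate of the Toda shift by the involution, and the trivial maps $u\mapsto u+2\pi in$ (SG) and $(q,r)\mapsto(cq,r/c)$ (NLS). For SG, Fact \ref{fact:classical}(1) is B\"acklund's original transformation. In Theorem A the factors are defined over an extension of the field of meromorphic germs. Their parameters are constants of that field, so they are constant along each solution $(u,z)$.

\section{Puiseux series solutions at $\lambda=\infty$}

Let $\cP=\bigcup_nK((s^{1/n}))$, with the derivations acting on coefficients. This field is algebraically closed. We write $f=O(1)$, and call $f$ bounded, if $f$ has no negative powers of $s$. Otherwise $f$ has a pole. The estimate behind all our comparisons is
\begin{equation}\label{dlog}
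d\log f=O(1)\qquad\text{for every } f\in\cP\setminus\{0\}.
\end{equation}
Let $k^2=\lambda$ for KdV and SG, and $k=\lambda$ for NLS. Put
\[
\kappa=k\,dx+4k^3dt\ \ \text{(KdV)},\quad \kappa=k\,dx\ \ \text{(SG)},\quad \kappa=k\,dx+2k^2dt\ \ \text{(NLS)}.
\]
Fix a generic solution $u$ in $K$. Solving the $x$-equation recursively gives a series $y_+\in K((k^{-1}))$:
\[
y_+=k-\frac q{2k}+\frac{q_x}{4k^2}+\cdots\ \ \text{(KdV, SG)},\qquad y_+=\frac r{2k}+\cdots\ \ \text{(NLS)}.
\]
For $j\geq1$, the coefficient of $k^{-j}$ is a nonzero rational multiple of $\partial_x^{j-1}q$, respectively $\partial_x^{j-1}r$, plus terms of lower order. Substitution gives
\begin{equation}\label{eta}
\eta(y_+)=\kappa+\sum_{j\ge1}(\rho_j\,dx+\sigma_j\,dt)k^{-j}.
\end{equation}
A second solution $y_-$ is obtained by $k\mapsto-k$ for KdV and SG, and by the involution for NLS. In all cases $\eta^x(y_-)=-k+O(1)$. We call $y_\pm$ the \emph{branches}.

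\begin{lemma}\label{lem:branches}
Let $\lambda\ne0$ be a constant of $\cP$.
\begin{enumerate}
\item If $\lambda$ is bounded, every solution of the $x$-equation in $\cP$ is bounded.
\item If $\lambda$ has a pole, the branches are the only solutions of the $x$-equation in $\cP$. They solve the whole system \eqref{ric}, and $\eta(y_\pm)=\pm\kappa+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $y$ had a pole, $U_{12}y^2$ would dominate the other terms.

(2) Distinct solutions of the $x$-equation satisfy
\begin{equation}\label{diff}
\partial_x\log(y_1-y_2)=-\eta^x(y_1)-\eta^x(y_2).
\end{equation}
By \eqref{dlog}, a third solution $y$ would have both $\eta^x(y)=-k+O(1)$ and $\eta^x(y)=k+O(1)$, which is absurd. Let $f$ be the difference between the two sides of the $dt$-component of \eqref{ric} at $y_\pm$. Compatibility gives $f_x=-2\eta^x(y_\pm)f$, so $f=0$ by \eqref{dlog}. Now \eqref{diff} also holds for $\partial_t$, and so $\eta(y_-)=-\eta(y_+)+O(1)$.
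\end{proof}

In particular the forms $\rho_j\,dx+\sigma_j\,dt$ are closed. They are the usual conservation laws. We need the following well-known property of their variational derivatives $\mathsf E(\rho_j)$ with respect to $u$.

\begin{fact}\label{fact:densities}
There is an infinite set of $j$ for which the differential polynomials $\mathsf E(\rho_j)$ are linearly independent.
\end{fact}

Indeed, for KdV, $\mathsf E(\rho_{2i+3})$ is a Gelfand--Dickey polynomial of order exactly $2i$ \cite{Di}. For SG, the chain rule then gives order exactly $2i+4$ in $u$. For NLS, the quadratic part of $\rho_j$ is a nonzero multiple of $q\,\partial_x^{j-1}r$.

Now let $k$ be an indeterminate. Let $\cM_\pm=K((k^{-1}))\psi_\pm^2$, where $\psi^2_\pm$ is a symbol with $d(\psi_\pm^2)=2\eta(y_\pm)\psi_\pm^2$.

\begin{lemma}\label{lem:generic}
Let $F$ be a subfield of $K((k^{-1}))$ generated over $K(\lambda)$ by elements of $C((k^{-1}))$.
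\begin{enumerate}
\item The $x$-equation has no solution algebraic over $F$. In particular, both branches are transcendental over $F$.
\item The $F$-span $\cW$ of $\psi_+^2$, $y_+\psi_+^2$, $y_+^2\psi_+^2$ is an irreducible $F[\partial_x]$-module of dimension $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $s=k^{-1}$. An algebraic solution lies in $\cP$, so it is a branch. It is algebraic over $K_1((s))$ for some finitely generated field extension $K_1$ of $C$. Its coefficients therefore lie in $K_1^{alg}$. But the coefficients of a branch have infinite transcendence degree over $C$, since $u$ is generic.

(2) By (1), $\cW$ is the space of binary quadratic forms in the entries of $\Phi$. The discriminant is an invariant nondegenerate form on $\cW$. So if $\cW$ is reducible, it contains an invariant line $F\,Q(y_+)\psi_+^2$. The zeros in $\mathbb P^1$ of the corresponding binary form solve the $x$-equation. Finite zeros are excluded by (1), and $\infty$ is not a solution since $U_{12}\ne0$.
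\end{proof}

\section{The linearized equation}

\subsection{The linearized equation on the branches}
Let $\cL_u$ be the left $\cD$-module generated by the symbol $\delta u$ (a pair of symbols for NLS), subject to the linearized equation. The variations of the jet coordinates form a $K$-basis of $\cL_u$. Fact \ref{fact:lax} gives $\cD$-linear maps $\varphi_\pm:\cL_u\to\cM_\pm$, and $\varphi_+(\cL_u)\subseteq\cW$.

Let $\Psi=K((\partial_x^{-1}))$ be the skew field of pseudodifferential operators. It contains the skew field of fractions $K(\partial_x)$ of $K[\partial_x]$. The operator $\partial_x$ acts on $\cM_\pm$ with leading term $\pm2k$, so $\cM_\pm$ is a one-dimensional vector space over $\Psi$. Put $\cS_u=K(\partial_x)\otimes_{K[\partial_x]}\cL_u$. All these spaces carry an action of $\partial_t$ satisfying the Leibniz rule, and \emph{submodules and morphisms are required to respect it}.

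The dimension of $\cS_u$ is $1$ for KdV and $2$ for NLS. It is also $1$ for SG, because the relation $\partial_x\partial_t^j\delta u=\partial_t^{j-1}(\cosh u\,\delta u)$ shows that $\cL_u/K[\partial_x]\delta u$ is torsion.

\begin{lemma}\label{lem:linear}
Let $u$ be generic.
\begin{enumerate}
\item The maps $\varphi_\pm$ identify $\Psi\otimes\cL_u$ with $\cM_+$ for KdV and SG, and with $\cM_+\oplus\cM_-$ for NLS. In the last case $\cM_+\not\cong\cM_-$.
\item $\varphi_+$ is injective, so that $\cL_u\subseteq\cS_u\subseteq\cM_+$. In particular $\cL_u$ is torsion-free over $K[\partial_x]$, and for SG also over $K[\partial_t]$.
\item $\cS_u$ has no nonzero proper submodule.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For KdV and SG we have a nonzero map between lines. For NLS, use the generators $\psi_+^2$ and $y_-^2\psi_-^2$. The matrix of $(\varphi_+,\varphi_-)$ is then the identity plus terms of negative order, so it is invertible. Moreover $\partial_t$ acts on $\cM_\pm$ with leading term $\pm\partial_x^2$.

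(2) The case of KdV is clear. In general, $\varphi_+(\omega)=Q_\omega(y_+)\psi_+^2$ for a polynomial $Q_\omega$ over $K(\lambda)$, and the same polynomial serves for every solution of \eqref{ric}. If $\varphi_+(\omega)=0$, then $Q_\omega=0$ by Lemma \ref{lem:generic}. For NLS this gives $\varphi_-(\omega)=0$, and so $\omega=0$ by (1).

For SG, write $\omega=(B_1(\partial_x)+B_2(\partial_t)\partial_t)\delta u$. The second summand has image of lower degree in $k$ than $\varphi_+(\delta u)$, so $B_1=0$. Since $Q_\omega=0$, the element $\omega$ also vanishes on the branch at $\lambda=0$ supplied by the involution. There $\partial_t$ raises degrees, so $B_2=0$. The involution also gives the statement about $K[\partial_t]$.

(3) Only NLS needs an argument. A submodule of dimension one would span a line in $\cM_+\oplus\cM_-$, and by (1) this line is a summand. But neither projection has a kernel on $\cS_u$, by (2) and the involution.
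\end{proof}

\subsection{Rigidity of the branches}
The module $\cM_+$ has many endomorphisms over a large differential field, since one can differentiate $\psi_+^2$ with respect to $k$. The following finiteness condition rules these out.

\begin{defn}
A solution $u$ is \emph{free in $K$} if there are a finitely generated $\cD$-module $\Omega$ and a derivation $\delta:K\to\Omega$, commuting with $\partial_x$ and $\partial_t$, such that the induced map $\cL_u\to\Omega$ is injective.
\end{defn}

A free solution is generic. Fix one, and let $\mathcal U$ be a sufficiently saturated differentially closed field containing $K$. Choose $x,w_1,w_2,\ldots\in\mathcal U$ with
\[
\partial_xx=1,\qquad\partial_tx=0,\qquad dw_j=\rho_j\,dx+\sigma_j\,dt,
\]
and put $\hat K=K(x,w_1,w_2,\dots)$. Let $\partial$ denote $\partial_t$ for SG and $\partial_x$ otherwise. Let $K_0$ and $\hat K_0$ be the kernels of $\partial$ in $K$ and $\hat K$. Finally let $K'$ be the differential field generated by $K$, $\hat K_0$ and $x$.

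\begin{lemma}\label{lem:potentials}
Some $w_j$ does not lie in $K'$.
\end{lemma}

\begin{proof}
The $K$-span of $\delta K_0$ is a $\cD$-submodule of $\Omega$ that is torsion over $K[\partial]$. By Lemma \ref{lem:linear}(2) it meets $\cL_u$ trivially. After dividing by it, we may assume $\delta K_0=0$.

The fields $K$ and $\hat K_0$ are linearly disjoint over $K_0$, so $\delta$ extends to their compositum with $\delta\hat K_0=0$. It extends further to $K'$, with $\delta x=0$ if $x$ is transcendental over the compositum. We obtain $\delta:K'\to\Omega'=K'\otimes\Omega$, still commuting with both derivations. Put $\cL'=K'\otimes\cL_u$.

Suppose that all the $w_j$ lie in $K'$. The classes of the $\delta w_j$ in $\Omega'/\cL'$ are killed by $\partial_x$ and $\partial_t$, so their span is a submodule. As $K'[\partial_x,\partial_t]$ is noetherian, this span has finite dimension. A shortest linear relation among such classes has constant coefficients once one of them is normalized to $1$. Hence there is a nontrivial combination
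\[
\omega=\sum c_j\,\delta w_j\in\cL'
\]
with constant $c_j$ and with $j$ running over the set in Fact \ref{fact:densities}.

We claim that $\omega\in K'[\partial_x]\delta u$. This is automatic for KdV and NLS. For SG, the element $\partial_t\omega=\sum c_j\delta\sigma_j$ lies in $K'[\partial_x]\delta u$. If the highest $t$-derivative in $\omega$ were $\partial_t^i\delta u$ with $i\geq1$, then $\partial_t\omega$ would involve $\partial_t^{i+1}\delta u$. This proves the claim.

Integrating by parts in $\partial_x\omega=\sum c_j\delta\rho_j$ now gives $\sum c_j\mathsf E(\rho_j)=0$. Since $u$ is generic, this contradicts Fact \ref{fact:densities}.
\end{proof}

\begin{prop}\label{prop:rigid}
If $u$ is free in $K$, then every $\Psi$-linear endomorphism $\theta$ of $\cM_+$ commuting with $\partial_t$ is multiplication by an element of $C((k^{-1}))$.
\end{prop}

\begin{proof}
Write $\theta(\psi_+^2)=H\psi_+^2$ with $H\in\Psi$. Extend $\theta$ to $\mathcal U((k^{-1}))\psi_+^2$ by $P\psi_+^2\mapsto PH\psi_+^2$. The extension commutes with $\partial_t$ and with the differential automorphisms of $\mathcal U$ over $K$, acting on coefficients.

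By \eqref{eta}, the element
\[
\phi=\exp\Big(-2\sum_{j\ge1}w_jk^{-j}\Big)\psi_+^2
\]
satisfies $d\phi=2\kappa\phi$. It is therefore killed by $\partial_t-\partial_x^3$ for KdV, by $\partial_t$ for SG, and by $\partial_t-\partial_x^2$ for NLS. The same operator kills $\theta(\phi)=g\phi$, where $g\in\hat K((k^{-1}))$. For SG this says $g_t=0$. In the other two cases it says
\begin{equation}\label{geq}
g_t=\big((2k+\partial_x)^m-(2k)^m\big)g,\qquad m=3\text{ or }2.
\end{equation}
By induction, each coefficient of a solution of \eqref{geq} is killed by a power of $\partial_x$, and so lies in $\hat K_0[x]$. In every case, then, $g$ has coefficients in $K'$.

By Lemma \ref{lem:potentials}, some differential automorphism $\tau$ of $\mathcal U$ over $K'$ moves one of the $w_j$. The differences $\tau w_j-w_j$ are constants. Thus $\tau\phi=c(k)\phi$, where $c(k)=1+O(k^{-1})$ has constant coefficients and $c\ne1$. On the one hand, $\theta(\tau\phi)=\tau(g\phi)=c(k)g\phi$. On the other hand, $\tau\phi=c(\partial_x/2)\phi$, so
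\[
\theta(\tau\phi)=c(\partial_x/2)(g\phi)=\Big(\sum_{n\ge0}\frac{c^{(n)}(k)}{2^nn!}\,\partial_x^ng\Big)\phi .
\]
The terms with $n\geq1$ must therefore add up to zero. If $g_x\ne0$, the term with $n=1$ has larger degree than all later ones. Hence $g_x=0$, and then $g_t=0$ by \eqref{geq}. So $\theta$ is multiplication by the constant series $g$. It lies in $C((k^{-1}))$ because $\theta$ preserves $\cM_+$.
\end{proof}

\section{Transformations between solutions}

A \emph{frame} is a pair of commuting derivations $\partial_{\tilde x},\partial_{\tilde t}$ forming a basis of $K\partial_x+K\partial_t$. It is \emph{adapted} if its dual basis has the form
\[
d\tilde x=\alpha\,dx+\beta\,dt,\qquad d\tilde t=\gamma\,dt\qquad(\alpha,\beta,\gamma\in K),
\]
with $\beta=0$ in the case of SG. An adapted frame defines the same rings $\cD$, $K[\partial_x]$ and $\Psi$ as the original one. Both theorems will follow from the next statement.

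\begin{thm}\label{thm:main}
Let $u$ be free in $K$. Let $\tilde u$ be a generic solution in $K$ of the same equation with respect to an adapted frame. Suppose that there is a nonzero $\cD$-linear map $\cL_{\tilde u}\to\cS_u$. Then $\tilde u$ is obtained from $u$ by finitely many classical transformations, followed by a point symmetry. If the two frames are equal, no point symmetry is needed.
\end{thm}

We keep these hypotheses through Section 5.3, and mark the objects attached to $\tilde u$ with a tilde.

\subsection{The normal form}

\begin{prop}\label{prop:normal}
For NLS, apply the involution to $\tilde u$ if necessary. Then $\tilde k$ can be identified with a series of degree one in $C((k^{-1}))$ in such a way that $\tilde y_+=G(y_+)$ for a M\"obius map $G$ over $F=K(\lambda,\tilde\lambda)$. For every solution $y$ of \eqref{ric} in an extension of $F$, the element $G(y)$ solves the Riccati system of $\tilde u$, and
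\begin{equation}\label{normal}
\tilde\eta(G(y))=\eta(y)-\tfrac12\,d\log G'(y).
\end{equation}
\end{prop}

\begin{proof}
The map $\cL_{\tilde u}\to\cS_u\subseteq\cM_+$ extends to a nonzero morphism $\Psi\otimes\cL_{\tilde u}\to\cM_+$. By Lemma \ref{lem:linear}(1), it factors through an isomorphism $\theta:\tilde\cM_+\to\cM_+$, after we use the involution to exchange $\tilde\cM_\pm$ if necessary.

Being $\Psi$-linear, $\theta$ shifts degrees by a fixed amount. It carries multiplication by $\tilde k$ to an endomorphism of $\cM_+$ that raises degrees by one. By Proposition \ref{prop:rigid}, this endomorphism is multiplication by a series of degree one in $C((k^{-1}))$, which we identify with $\tilde k$. Then $K((\tilde k^{-1}))=K((k^{-1}))$, and $\theta$ is linear over this field. We use $\theta$ to identify $\tilde\cM_+$ with $\cM_+$.

Form $\cW$ and $\tilde\cW$ over $F$. Every nonzero element of $\cS_u$ is sent to a nonzero element of $\cL_u$ by some operator in $K[\partial_x]$. Hence the images of $\cL_{\tilde u}$ and $\cL_u$ meet nontrivially, and $\cW\cap\tilde\cW\ne0$. By Lemma \ref{lem:generic}, $\cW$ is irreducible of dimension $3$. Since $\dim\tilde\cW\le3$, we get $\cW=\tilde\cW$. Taking ratios of elements gives $F(y_+)=F(\tilde y_+)$. As $y_+$ is transcendental over $F$, it follows that $\tilde y_+=G(y_+)$ for a M\"obius map $G$.

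Let $R$ be the right side of \eqref{ric}, and let $G^d$ be the result of applying $d$ to the coefficients of $G$. The equality $G^d+G'R=\tilde R(G)$ holds at the transcendental element $y_+$, so it holds identically. Thus $G$ carries solutions to solutions. The value $\infty$ does not occur, since $\tilde U_{12}\ne0$. Differentiating the identity with respect to $y$ and using $R'=-2\eta$ gives \eqref{normal}.
\end{proof}

The same differentiation is used for a pair of Riccati equations in \cite[Section 6.3]{EN}.

\subsection{The independent variables}

\begin{prop}\label{prop:frame}
The two frames, and the parameters $\lambda$ and $\tilde\lambda$, are related as in one of the substitutions in the table of Fact \ref{fact:point}.
\end{prop}

\begin{proof}
By linear disjointness, every $C$-embedding of $C(\lambda,\tilde\lambda)$ into the constants of $\cP$ extends to a differential $K$-embedding $F\to\cP$. Call such an embedding a \emph{place}. The constants of $\cP$ form an algebraically closed field of infinite transcendence degree over $C$. So every element of $C(\lambda,\tilde\lambda)\setminus C$ has a pole at some place.

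Consider a place where $\lambda$ has a pole. By \eqref{normal} and \eqref{dlog}, we have $\tilde\eta(G(y_+))=\kappa+O(1)$. Lemma \ref{lem:branches} shows that $\tilde\lambda$ has a pole too, and that $G(y_+)$ is a branch. Therefore
\begin{equation}\label{compare}
\pm\tilde\kappa=\kappa+O(1).
\end{equation}
Using $G^{-1}$, we see conversely that every pole of $\tilde\lambda$ is a pole of $\lambda$. For KdV and SG we absorb the sign in \eqref{compare} into $\tilde k$. The $dx$-component gives $\pm\alpha\tilde k=k+O(1)$, so $\alpha\in C$.

\emph{KdV.} The $dt$-component is $4\gamma\tilde k^3+\beta\tilde k=4k^3+O(1)$. Hence $\gamma=\alpha^3$ and
\[
\lambda=\alpha^2\tilde\lambda+\frac{\beta}{6\alpha}+O(k^{-1}).
\]
So $\lambda-\alpha^2\tilde\lambda$ is bounded at every place. It is therefore an element $c$ of $C$, and $\beta=6\alpha c$.

\emph{NLS.} The $dt$-component is $\pm(2\gamma\tilde k^2+\beta\tilde k)=2k^2+O(1)$. The sign therefore equals $\gamma/\alpha^2$ at every pole. It is $+$ for the inclusion $F\subseteq K((k^{-1}))$, so it is always $+$ and $\gamma=\alpha^2$. Thus $\lambda-\alpha\tilde\lambda$ is bounded at every place and equals some $c\in C$. The $dt$-component now gives $\beta=4\alpha c$.

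\emph{SG.} At the poles, $\lambda/\tilde\lambda$ has leading term $\alpha^2$. Apply the involution to both solutions and repeat the argument. It shows that $\lambda$ and $\tilde\lambda$ vanish at the same places, and that $\lambda/\tilde\lambda$ has leading term $\gamma^{-2}$ there. So $\lambda/\tilde\lambda$ is bounded at every place and lies in $C$. Hence $\lambda=\alpha^2\tilde\lambda$ and $\alpha\gamma=\pm1$.
\end{proof}

\subsection{Factorization}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply to $\tilde u$ the point symmetry given by Proposition \ref{prop:frame}. For NLS we first adjoin $E$, if necessary, without enlarging the constants. We may then assume that the frames are equal and that $\tilde\lambda=\lambda$. If the frames were equal at the outset, the involution was not used, since it would give $\gamma=-\alpha^2$, and the symmetry is trivial.

Represent $G$ by a matrix acting on $(1,y)^T$, with coprime entries in $K[\lambda]$ and monic determinant $\prod(\lambda-\lambda_j)$. As $G$ conjugates the two Riccati systems,
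\[
dG=\tilde AG-GA+\mu G,\qquad \mu=\tfrac12\,d\log\det G=-\tfrac12\sum\frac{d\lambda_j}{\lambda-\lambda_j}.
\]
The entries of $G$ are coprime, so $\mu$ has no finite pole in $\lambda$, except possibly at $\lambda=0$ for SG. Hence every $\lambda_j$ is constant, and
\begin{equation}\label{gauge}
dG=\tilde AG-GA.
\end{equation}
We now remove classical factors from the right of $G$. The Riccati system of each intermediate solution is conjugate over $K(\lambda)$ to that of $u$. By Lemma \ref{lem:generic}, neither $0$ nor $\infty$ solves its $x$-equation. So $U_{12}U_{21}\ne0$ at every step.

Suppose that $\det G$ has a root $\lambda_1$. Then $G(\lambda_1)$ has rank one. By \eqref{gauge}, its kernel is stable under $\partial_x-U(\lambda_1)$, and so it is spanned by a vector $(1,y_1)^T$. Unless we are in the case of SG with $\lambda_1=0$, the kernel is also stable under $\partial_t-V(\lambda_1)$, and $y_1$ solves \eqref{ric}. In the remaining case the kernel is stable under the residue of $V$ at $\lambda=0$. This residue is a nonzero nilpotent matrix with kernel spanned by $(1,u_x/2)^T$, so $y_1=u_x/2$.

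Let $G_1$ be the corresponding matrix in Fact \ref{fact:classical}(1) or (2). It has determinant $\pm(\lambda-\lambda_1)$, and $G_1(\lambda_1)$ has the same kernel as $G(\lambda_1)$. Hence $GG_1^{-1}$ is a polynomial matrix with coprime entries. It satisfies \eqref{gauge} with $u$ replaced by its classical transform. By induction on $\deg\det G$, we may assume $\det G\in C^\times$.

\emph{KdV and SG.} If the first row of $G$ is $(f,g)$, then \eqref{gauge} shows that the second row is $(f_x+(\lambda-q)g,\ f+g_x)$. So
\[
\det G=f^2+fg_x-f_xg-(\lambda-q)g^2,
\]
which has degree $\max(2\deg f,\,2\deg g+1)$. Therefore $g=0$ and $f\in C^\times$. This gives $\tilde A=A$, so that $\tilde q=q$, and for SG also $e^{\tilde u}=e^u$.

\emph{NLS.} Let $n$ be the degree of $G$ in $\lambda$. By \eqref{gauge}, the coefficient of $\lambda^n$ in $G$ is diagonal. If $n=0$, the off-diagonal entries of \eqref{gauge} give $(\tilde q,\tilde r)=(cq,r/c)$ with $c=G_{11}/G_{22}$. The diagonal entries then show that $c$ is constant.

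If $n>0$, the leading coefficient is singular. Up to the involution, it is $\operatorname{diag}(g,0)$. The $(1,2)$ entry of \eqref{gauge} shows that $2\lambda G_{12}-qG_{11}$ has degree less than $n$. From $\det G\in C^\times$ we get $\deg G_{22}\le n-2$. It follows that
\[
G\begin{pmatrix}0&-q\\ 1/q&2\lambda-q_x/q\end{pmatrix}
\]
has degree less than $n$. The second factor is the inverse of the matrix of the Toda shift, so induction on $n$ completes the proof.
\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem A]
Let $K$ be the algebraic closure of the field of meromorphic germs in the variables of Definition \ref{def:BT}. Let $\Omega$ be the space of one-forms in these variables, with coefficients in $K$, that vanish on $\partial_x$ and $\partial_t$. Lie derivatives make $\Omega$ a $\cD$-module, and this structure does not depend on the frame.

Write $\mathbf d$ for the exterior derivative, and put $\delta f=\mathbf df-f_x\mathbf dx-f_t\mathbf dt$. Then $\cL_u$ embeds in $\Omega$ with codimension $m$. So $u$ is free in $K$, and $K(\partial_x)\otimes\Omega=\cS_u$. The same construction in the variables $\tilde x,\tilde t$ gives a $\cD$-linear map $\cL_{\tilde u}\to\Omega$. By condition (3), this map is injective and $\tilde u$ is generic.

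It remains to adapt the frame. Over $K[\partial_x]$, the module $\Omega$ has rank $1$, $1$, $2$ for KdV, SG, NLS respectively. Write $\partial_x=a\partial_{\tilde x}+b\partial_{\tilde t}$. For KdV or NLS with $b\ne0$, this operator raises the order of every nonzero element of $\cL_{\tilde u}$ by $3$ or $2$, so $\cL_{\tilde u}$ has rank $3$ or $4$. For SG with $ab\ne0$, the module $\cL_{\tilde u}$ is free of rank $2$ on $\delta\tilde u$ and $\partial_{\tilde x}\delta\tilde u$. Each of these ranks exceeds that of $\Omega$, so none of these cases occurs. For SG the same reasoning applies to $\partial_t$.

The frame is therefore adapted, after applying the involution to $\tilde u$ in the case of SG if necessary. The map $\cL_{\tilde u}\to\cS_u$ is nonzero because $\cL_{\tilde u}$ is torsion-free. Now apply Theorem \ref{thm:main}. Once the frames agree, $\tilde x-x$ and $\tilde t-t$ are constants, which accounts for the translations.
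\end{proof}

\begin{proof}[Proof of Theorem B]
Let $K=L\langle u_1,\dots,u_n\rangle^{alg}$, and let $\delta:K\to\Omega=\Omega_{K/L}$ be the universal derivation. The module $\Omega$ is generated over $\cD$ by the $\delta u_i$, and each $\cL_{u_i}$ embeds in it. So each $u_i$ is free in $K$.

By hypothesis, $\bigoplus\cL_{u_i}\to\Omega$ has a nonzero kernel. This kernel is torsion-free over $K[\partial_x]$, by Lemma \ref{lem:linear}(2). Localization is exact, so $\bigoplus\cS_{u_i}\to K(\partial_x)\otimes\Omega$ also has a nonzero kernel, while it is injective on each summand. A simple submodule of this kernel projects nontrivially to at least two summands. By Lemma \ref{lem:linear}(3), we get $\cS_{u_i}\cong\cS_{u_j}$ for some $i\ne j$. Theorem \ref{thm:main} applies, with equal frames.
\end{proof}

We close with a consequence for the model theory of differentially closed fields with two commuting derivations. It may be compared with Kowalski's minimal type of Morley rank $\omega$, which comes from the inviscid Burgers equation \cite{Ko}.

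\begin{cor}
The generic type of KdV is geometrically trivial and has Lascar rank $\omega$.
\end{cor}

\begin{proof}
Solutions related by classical transformations have finite transcendence degree over each other. So Theorem B shows that pairwise independent generic solutions are independent. A solution that is not generic over $L$ has finite transcendence degree over $L$, and hence finite rank. The rank of the generic type is thus at most $\omega$.

Let $q$ be generic. Let $\tilde q$ be obtained from it by $n$ classical transformations with algebraically independent constants $\lambda_1,\dots,\lambda_n$. Then $\tilde q$ is generic. The M\"obius map conjugating the two Riccati systems is unique, since a fixed point of a nontrivial self-conjugacy would contradict Lemma \ref{lem:generic}. The $\lambda_j$ are the roots of the determinant of its matrix with coprime entries, so they are algebraic over $\mathbb Q\langle q,\tilde q\rangle$. They are algebraically independent over $\mathbb Q\langle q\rangle$. Hence the type of $\tilde q$ over $q$ has rank at least $n$, and $n$ is arbitrary.
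\end{proof}

\end{document}
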